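\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\Pos}{\mathbb N[q^{\pm\frac12}]}
\newcommand{\g}{\mathfrak g}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\tU}{\widetilde{\mathcal U}}
\newcommand{\tK}{\widetilde K}
\newcommand{\N}{\mathsf N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}
\newcommand{\f}{\mathbf f}
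\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\wt}{\operatorname{wt}}

\title{Canonical bases of quantum loop algebras of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We realize the whole quantum loop algebra $\U_q(L\mathfrak{gl}_n)$ as a stable limit of Hall algebras of self-injective Nakayama algebras. As a consequence, it admits a self-adjoint basis whose structural coefficients, for both the product and the coproduct, lie in $\mathbb N[q^{\frac12},q^{-\frac12}]$. For $n\geq 3$ the basis is permuted by the affine braid group. We also show that every symmetrizable Kac--Moody quantum group has a basis with positive product and coproduct, and that outside finite type no such basis contains the Cartan monomials and both dual canonical bases.
\end{abstract}

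\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Canonical bases were first constructed for one half of a quantum group and for its modified form \cite{Lus}. For $\g$ of type ADE, the quantum group $\U_q(\g)$ itself is now known to carry positive bases. Qin \cite{Qin} obtained one from cyclic quiver varieties. Shen \cite{Sh} obtained one from a cluster realization of $\U_q(\g)$, and proved that it is self-adjoint and invariant under the braid group. Both constructions rely on the finiteness of the Weyl group. In this paper we construct a basis with all these properties for a quantum group of infinite type.

\smallskip

Set $\LL=\Z[q^{\pm\frac12}]$ and $\KK=\mathbb Q(q^{\frac12})$. Fix $n\geq2$. Let $H$ be the Hall algebra of nilpotent representations of the cyclic quiver with $n$ vertices. Its Drinfeld double at level zero is the quantum loop algebra $\U=\U_q(L\mathfrak{gl}_n)$. Here we take the Cartan part of $\U$ to be the group algebra of the root lattice $Q_0$ of $\mathfrak{sl}_n$. The algebra $\U$ is a quotient of a graded algebra $\tU$ in which the Cartan generators are not inverted (Section \ref{sec.loop}).

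The representations killed by all paths of length $mn$ are the modules over a self-injective Nakayama algebra. Let $\cH_m$ be their Hall algebra, extended by grading operators (Section \ref{sec.kappa}). It involves only one copy of $H$. Our first result says that it nevertheless contains both halves of $\tU$, in a range of degrees that grows with $m$.

\begin{theorem}\label{main1}
For every $m\geq 1$ there is a natural injective linear map
\[
\kappa_m:~\tU_{<mn}\longrightarrow \cH_m
\]
on the part of $\tU$ of degree less than $mn$. It preserves all products of degree less than $mn$, and the maps $\kappa_m$ intertwine the coproducts.
\end{theorem}

The map $\kappa_m$ sends the positive half to short modules, the negative half to their syzygies, and the Cartan generators to projective modules. Theorem \ref{main1} is proven in Section \ref{sec.real}. Pulling back the dual canonical basis of $\cH_m$, we obtain our main result.

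\begin{theorem}\label{main2}
The quantum loop algebra $\U_q(L\mathfrak{gl}_n)$ has a natural basis $\bB$ with the following properties.
\begin{itemize}
\item[a)] The structural coefficients of the product and of the coproduct are in $\Pos$.
\item[b)] The set $\bB$ is preserved by the rotation of the Dynkin diagram and by the Chevalley involution. If $n\geq3$, it is preserved by Lusztig's action of the affine braid group.
\item[c)] Every element of $\bB$ is self-adjoint.
\item[d)] The basis is parametrized by $\mathcal M\times Q_0\times\mathcal M$, where $\mathcal M$ is the set of multisegments over $\Z/n$. It contains the dual canonical bases of both halves.
\end{itemize}
\end{theorem}

Theorem \ref{main2} is proven in Section \ref{sec.basis}. The next result shows what remains true for a general Kac--Moody algebra. Its second part applies to $\widehat{\mathfrak{sl}}_n$, so the direct analogue of Theorem \ref{main2} fails for that algebra.

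\begin{theorem}\label{main3}
Let $\g$ be a symmetrizable Kac--Moody algebra.
\begin{itemize}
\item[a)] The Hopf algebra $\U_q(\g)$ has a basis for which the structural coefficients of the product and of the coproduct are in $\mathbb N[q^{\pm1}]$.
\item[b)] Suppose that $\g$ is not of finite type. Then no basis of $\U_q(\g)$ whose multiplication has structural coefficients in $\LL$ contains all the $K_\mu$ and, up to powers of $q^{\frac12}$, the dual canonical bases of both halves.
\end{itemize}
\end{theorem}

Let us compare these statements with earlier work.

\begin{itemize}
\item Berenstein and Greenstein \cite{BG} defined a double canonical basis for every Kac--Moody algebra. They multiply products of dual canonical basis elements by cyclotomic factors, prove that these factors are trivial in finite type, and observe that braid invariance fails for their basis in infinite type. Part b) of Theorem \ref{main3} shows that such factors are unavoidable in every infinite type. For type ADE, see also Lu and Pan \cite{LPa}.

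\smallskip
\item Positivity beyond finite type is known for \emph{modified} quantum groups, see \cite{FS,FH}. These algebras have no unit, and their bases are not bases of $\U$.

\smallskip
\item Bridgeland \cite{Bri} realized whole quantum groups by $2$-periodic complexes, and Lu and Peng \cite{LPe} extended this to all hereditary categories. Gorsky \cite{Go} studied Hall algebras of Frobenius categories localized at the projectives. Theorem \ref{main1} follows the same circle of ideas. Its new feature is that the Frobenius category sits inside a hereditary category with finitely many orbits in each dimension, where Lusztig's perverse sheaves are available.

\smallskip
\item The normal ordering of Section \ref{sec.normal} is a form of the cocycle twist of \cite{DT}. It corresponds to the basis of complexes in \cite{Bri,LPe}, and a twisted product of this kind underlies the iHopf algebras of \cite{CLPRW}. Part a) of Theorem \ref{main3} is a short consequence of it. To prove braid invariance, we use the characterization of signed bases by almost orthonormality, due to Kashiwara and Lusztig \cite[\S14.2]{Lus}.

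\smallskip
\item We do not prove an affine version of the cluster isomorphism of \cite{Sh}. Loop algebras of other types, and braid invariance for $n=2$, are also left open.
\end{itemize}

\section{Preliminaries on Drinfeld Doubles}

\subsection{Definitions}
Let $Q=\bigoplus_{i\in I}\Z\alpha_i$ be a lattice with a symmetric form $(~,~)$, and let $Q^+=\bigoplus\mathbb N\alpha_i$. For $x\in Q$, write $|x|$ for the sum of its coordinates. Let $H=\bigoplus_{x\in Q^+}H_x$ be a graded algebra with $H_0=\KK$ and finite-dimensional components. We assume that $H$ is a twisted bialgebra. That is, it has a graded coproduct $r(\xi)=\sum\xi_1\otimes\xi_2$ which is multiplicative for the product
\begin{equation}\label{twist}
(\xi\otimes\eta)(\xi'\otimes\eta')=q^{(\wt\eta,\,\wt\xi')}\,\xi\xi'\otimes\eta\eta'.
\end{equation}
We also fix a nondegenerate graded symmetric form on $H$ with $(1,1)=1$ and $(\xi,\eta\eta')=(r\xi,\eta\otimes\eta')$. The weights of $\xi,\eta,\xi_1,\dots$ are denoted by $x,y,x_1,\dots$.

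Let $B^+$ be generated by a copy $H^+$ of $H$ and group-like elements $K_\mu$, $\mu\in Q$. Let $B^-$ be generated by a copy $H^-$ and group-like elements $\tK_\mu$. The Hopf algebra structures are given by
\[
K_\mu\xi^+=q^{(\mu,x)}\xi^+K_\mu,\qquad \Delta(\xi^+)=\sum\xi_1^+K_{x_2}\otimes\xi_2^+,
\]
\[
\tK_\mu\xi^-=q^{(\mu,x)}\xi^-\tK_\mu,\qquad \Delta(\xi^-)=\sum\xi_2^-\otimes\xi_1^-\tK_{x_2}.
\]
The pairing $\varphi(\xi^+K_\mu,\eta^-\tK_\nu)=q^{(\mu,\nu)}(\xi,\eta)$ satisfies, in Sweedler notation for $\Delta$,
\[
\varphi(a,bb')=\sum\varphi(a_1,b)\varphi(a_2,b'),\qquad \varphi(aa',b)=\sum\varphi(a,b_2)\varphi(a',b_1).
\]
The \emph{Drinfeld double} $\D(H)=B^+\otimes B^-$ is the Hopf algebra with the cross relation
\begin{equation}\label{cross}
\sum\varphi(a_1,b_1)\,b_2a_2=\sum a_1b_1\,\varphi(a_2,b_2),\qquad a\in B^+,~b\in B^-.
\end{equation}
Its \emph{Chevalley involution} $\omega$ is the algebra automorphism exchanging $\xi^+$ with $\xi^-$ and $K_\mu$ with $\tK_\mu$.

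The algebra $\D(H)$ is bigraded: $\xi^+$ has bidegree $(x,0)$, $\xi^-$ has bidegree $(0,x)$, and $K_\mu,\tK_\mu$ have bidegree $(\mu,\mu)$. An element of bidegree $(w,\lambda)$ has \emph{weight} $w-\lambda$ and \emph{degree} $|w|+|\lambda|$. Conjugation by $K_\mu\tK_\nu$ multiplies an element of weight $\beta$ by $q^{(\mu-\nu,\beta)}$.

Whenever two elements of an algebra satisfy $vu=q^cuv$, we write
\[
u\diamond v=q^{c/2}uv.
\]
On a family of pairwise $q$-commuting elements, $\diamond$ is commutative and associative.

\subsection{Normal ordering}\label{sec.normal}
Let $\bar\varphi(a,b)=\varphi(Sa,b)$ be the convolution inverse of $\varphi$. For $a\in B^+$ and $b\in B^-$, set
\begin{equation}\label{defN}
\N(a,b)=\sum\bar\varphi(a_1,b_1)\,a_2b_2=\sum b_1a_1\,\bar\varphi(a_2,b_2).
\end{equation}
The two expressions agree by \eqref{cross}. We abbreviate $\N(\xi^+,\eta^-)$ to $\N(\xi,\eta)$.

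\begin{lemma}\label{lem.normal}
The map $\N:B^+\otimes B^-\to\D(H)$ is bijective, and $\omega\N(\xi,\eta)=\N(\eta,\xi)$. We have
\begin{gather}
ab=\sum\varphi(a_1,b_1)\,\N(a_2,b_2),\qquad ba=\sum\N(a_1,b_1)\,\varphi(a_2,b_2),\label{N1}\\
\N(a,b)\,\N(a',b')=\sum\varphi(a_1,b_1')\,\N(a_2a_1',\,b_1b_2')\,\varphi(a_2',b_2),\label{N2}\\
\Delta\N(a,b)=\sum\varphi(a_2,b_2)\,\N(a_1,b_1)\otimes\N(a_3,b_3),\label{N3}\\
\N(\xi^+K_\mu,\eta^-\tK_\nu)=q^{-(\mu,y)-(x+\mu,\nu)}\,\N(\xi,\eta)K_\mu\tK_\nu.\label{N4}
\end{gather}
\end{lemma}

\begin{proof}
Inverting \eqref{defN} gives \eqref{N1} and the bijectivity. The involution $\omega$ reverses the coproduct, so it exchanges the two expressions in \eqref{defN}. From these two expressions we also get
\[
\N(aa',b)=\sum\bar\varphi(a_1,b_1)\,a_2\N(a',b_2),\qquad \N(a,bb')=\sum b_1\N(a_1,b')\,\bar\varphi(a_2,b_2).
\]
Equivalently,
\[
a\,\N(a',b')=\sum\varphi(a_1,b_1')\,\N(a_2a',b_2'),\qquad b\,\N(a',b')=\sum\N(a_1',b_1b')\,\varphi(a_2',b_2).
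\]
Therefore $\N(a,b)\N(a',b')$ equals
\[
\sum\bar\varphi(a_1,b_1)\,\varphi(a_2,b_2)\,\varphi(a_3,b_1')\,\N(a_4a_1',b_3b_2')\,\varphi(a_2',b_4).
\]
The first two factors cancel, which proves \eqref{N2}. Formula \eqref{N4} is the case where $a'$ and $b'$ are group-like. Finally, $\Delta\N(a,b)=\sum\N(a_1,b_1)\otimes a_2b_2$, and \eqref{N1} gives \eqref{N3}.
\end{proof}

\section{Basics on Hall Algebras}

\subsection{The cyclic quiver}
Let $I=\Z/n$, with arrows $i\to i+1$. Let $\cA$ be the category of finite-dimensional nilpotent representations over a field with $q^2$ elements. It is hereditary, with simple objects $S_i$. Its indecomposables are uniserial, and each is determined by its top and its length. The set $\mathcal M$ of isomorphism classes is therefore independent of the field. For indecomposable $Z$, the space $\Ext^1(S_i,Z)$ is one-dimensional if $Z$ has top $S_{i+1}$, and zero otherwise. Likewise, $\Ext^1(Z,S_i)$ is one-dimensional if $Z$ has socle $S_{i-1}$, and zero otherwise.

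Modules are denoted by capital letters, and their dimension vectors by the corresponding small letters. We write $\hom$ for $\dim\Hom$, and set
\[
x\cdot y=\sum x_iy_i,\qquad s(x,y)=\sum x_iy_{i+1},
\]
\[
\langle x,y\rangle=x\cdot y-s(x,y),\qquad \gamma(x,y)=x\cdot y+s(x,y),
\]
\[
(x,y)=\langle x,y\rangle+\langle y,x\rangle,\qquad \{x,y\}=\langle x,y\rangle-\langle y,x\rangle=\gamma(y,x)-\gamma(x,y).
\]
The vector $\delta=(1,\dots,1)$ satisfies $\langle\delta,x\rangle=\langle x,\delta\rangle=0$ for all $x$.

From now until Section \ref{sec.KM}, $H$ is the Hall algebra of $\cA$ \cite{Ri,Gr}. It has a basis $[X]$, $X\in\mathcal M$, with
\[
[X][Y]=q^{\langle x,y\rangle-2\hom(X,Y)}\sum_{e\in\Ext^1(X,Y)}[\text{middle term of }e],
\]
\[
r[Z]=\sum_{Y\subset Z}q^{\langle z-y,y\rangle}\,[Z/Y]\otimes[Y],\qquad ([X],[Y])=\delta_{XY}\,|\Aut X|.
\]
The coefficients are Laurent polynomials in $q$ that do not depend on the field. We regard $H$ as a twisted bialgebra over $\KK$, and check identities over finite fields.

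The \emph{standard basis} consists of the elements
\[
M_X=q^{\frac12\langle x,x\rangle-\hom(X,X)}\,[X].
\]
Separating the split extension, we get
\begin{equation}\label{split}
M_XM_Y=q^{\hom(Y,X)-\hom(X,Y)+\frac12\{x,y\}}\,M_{X\oplus Y}+(\text{nonsplit terms}).
\end{equation}
A nonsplit middle term has a smaller endomorphism ring than $X\oplus Y$. Hence the indecomposables generate the $\LL$-algebra $\mathbf H=\bigoplus\LL M_X$.

\subsection{The dual canonical basis}
Write $X<Y$ if $X\neq Y$ and $X$ lies in the closure of the orbit of $Y$. We use the following known result.

\begin{theorem}[{\cite{Lu91,VV}}]\label{thm.L}
The algebra $H$ has a basis $\{L_X\}_{X\in\mathcal M}$ and an anti-automorphism $*$ sending $q^{\frac12}$ to $q^{-\frac12}$ such that
\begin{itemize}
\item[1)] $L_X^*=L_X$ and $L_X\in M_X+\sum_{Y>X}q^{-1}\Z[q^{-1}]M_Y$;
\item[2)] the structural coefficients of the product and of $r$ are in $\Pos$.
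\end{itemize}
\end{theorem}

Up to a power of $q^{\frac12}$ depending on the weight, $\{L_X\}$ is dual to the basis of intersection complexes of orbits. The coproduct $r$ is dual to Lusztig's induction functor, and the product is dual to his restriction functor. Restriction is a hyperbolic localization. It therefore preserves purity, and commutes with Verdier duality up to exchanging the two factors \cite{Bra}.

Elements fixed by $*$ are called \emph{self-adjoint}. By 1), the only self-adjoint element of $\sum q^{-1}\Z[q^{-1}]M_Y$ is zero. If $Z$ is indecomposable of length $\ell$, some path of length $\ell-1$ acts nontrivially on $Z$. This open condition determines $Z$ among the modules of its dimension, so $Z$ is maximal for $<$. Thus
\begin{equation}\label{indec}
L_Z=M_Z\qquad\text{for indecomposable }Z.
\end{equation}

\begin{example}\label{ex.A2}
Let $n\geq3$, and let $Z$ be indecomposable of length $2$ with top $S_i$. Then $L_{S_i\oplus S_{i+1}}=M_{S_i\oplus S_{i+1}}-q^{-1}M_Z$, and
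\[
M_{S_{i+1}}M_{S_i}=q^{\frac12}L_{S_i\oplus S_{i+1}}+q^{-\frac12}L_Z,\qquad M_{S_i}M_{S_{i+1}}=q^{-\frac12}L_{S_i\oplus S_{i+1}}+q^{\frac12}L_Z.
\]
\end{example}

\subsection{The quantum loop algebra}\label{sec.loop}
Let $\D=\D(H)$. For a morphism $h$ of modules, denote its kernel, image and cokernel by $A$, $B$ and $C$. A morphism $X\to Y$ is an isomorphism from a quotient of $X$ to a submodule of $Y$. Hence \eqref{N1} and \eqref{N4} become
\begin{align}
[X]^+[Y]^-&=\sum_{h:X\to Y}q^{\langle y-x,b\rangle}\,\N([A],[C])\,\tK_b,\label{I}\\
[Y]^-[X]^+&=\sum_{h:Y\to X}q^{\langle x-y,b\rangle}\,\N([C],[A])\,K_b.\label{II}
\end{align}
Set $E_i=M_{S_i}^+$, $F_i=M_{S_i}^-$, $K_i=K_{\alpha_i}$ and $\tK_i=\tK_{\alpha_i}$. Then $[E_i,F_j]=\delta_{ij}(q^{-1}-q)(K_i-\tK_i)$, as in \cite{BG}.

The elements $\xi^+\eta^-K_\mu\tK_\nu$ with $\mu,\nu\in Q^+$ span a subalgebra $\D_{\geq0}$ of $\D$. It is also spanned by the elements $\N(\xi,\eta)K_\mu\tK_\nu$ with $\mu,\nu\in Q^+$. The elements $K_\delta$, $\tK_\delta$ and $K_i\tK_i$ are central.

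\begin{definition}
We set
\[
\tU=\D_{\geq0}\big/(K_\delta-\tK_\delta),\qquad \U=\tU\big/(K_i\tK_i-1,~K_\delta-1)=\D\big/(K_i\tK_i-1,~K_\delta-1).
\]
\end{definition}

The Hopf algebra $\U$ is the quantum loop algebra of $\mathfrak{gl}_n$, with Cartan part restricted to $Q_0=Q/\Z\delta$. See \cite[Chapter 2]{DDF} for the comparison with Drinfeld's presentation.

Let $\mathcal T$ be the set of tuples $\tau=(X,Y,\mu,\nu)\in\mathcal M^2\times(Q^+)^2$, where $(\mu+\delta,\nu)$ is identified with $(\mu,\nu+\delta)$. The \emph{standard basis} of $\tU$ is
\[
\bM_\tau=\N(M_X,M_Y)\diamond K_\mu\tK_\nu,\qquad\tau\in\mathcal T.
\]

\section{Nakayama Realization of the Quantum Loop Algebra}\label{sec.real}

\subsection{Short and long modules}
Let $\Lambda$ be the completed path algebra, and let $\zeta\in\Lambda$ be the sum of all paths of length $n$. The element $\zeta$ is central. Let $\cA_m\subset\cA$ be the category of modules killed by $\zeta^m$, and write $\Ext_m$ for extensions in $\cA_m$. Let $P_i$ be the indecomposable of length $mn$ with top $S_i$. In $\cA_m$, it is the projective cover of $S_i$ and the injective hull of $S_{i-1}$. For $y\in Q^+$, set
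\[
P(y)=\bigoplus P_i^{\,y_i},\qquad I(y)=\bigoplus P_{i+1}^{\,y_i}.
\]
Both have dimension $m|y|\delta$. For $W\in\cA_m$ we have
\begin{equation}\label{homP}
\begin{gathered}
\hom(P(y),W)=\hom(W,I(y))=w\cdot y,\\
\hom(W,P(y))=s(w,y),\qquad \hom(I(y),W)=s(y,w).
\end{gathered}
\end{equation}

Every $Y\in\cA_m$ has a standard resolution $0\to R'\to R\to Y\to0$ over $\Lambda$, where $R=\bigoplus\Lambda e_i\otimes Y_i$ and $R'\cong\bigoplus\Lambda e_{i+1}\otimes Y_i$. We define
\[
\widetilde Y=R'/\zeta^mR.
\]
Since $\zeta^mR/\zeta^mR'\cong Y$, there are exact sequences
\begin{equation}\label{seqs}
0\to\widetilde Y\to P(y)\xrightarrow{\pi}Y\to0,\qquad 0\to Y\to I(y)\to\widetilde Y\to0.
\end{equation}
Thus $Y\mapsto\widetilde Y$ is an exact functor. On the stable category of $\cA_m$ it induces the syzygy functor, which is an equivalence. The dimension of $\widetilde Y$ is $m|y|\delta-y$. For a submodule $Y_2\subset Y$ with quotient $Y_1$, Schanuel's lemma and its dual give
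\begin{equation}\label{schanuel}
\pi^{-1}(Y_2)\cong\widetilde Y_1\oplus P(y_2),\qquad I(y)/Y_2\cong\widetilde Y_2\oplus I(y_1).
\end{equation}

\begin{lemma}\label{lem.ext}
Suppose that $|x|+|y|\leq mn$.
\begin{itemize}
\item[1)] We have $\hom(X,\widetilde Y)=s(x,y)$ and $\Ext^1_m(X,\widetilde Y)=\Hom(X,Y)$. The extension given by $h:X\to Y$ has middle term $A\oplus\widetilde C\oplus P(b)$.
\item[2)] We have $\hom(\widetilde Y,X)=s(y,x)$ and $\Ext^1_m(\widetilde Y,X)=\Hom(Y,X)$. The extension given by $h:Y\to X$ has middle term $C\oplus\widetilde A\oplus I(b)$.
\item[3)] The map $\Ext^1(X,Y)\to\Ext^1_m(\widetilde X,\widetilde Y)$ is bijective, and
\[
\hom(\widetilde X,\widetilde Y)=\hom(X,Y)+m|x||y|-\gamma(x,y).
\]
\end{itemize}
\end{lemma}

\begin{proof}
1) The image of a map $X\to P(y)$ lies in $\operatorname{rad}^{mn-|x|}P(y)$, which is killed by $\pi$. The first two claims now follow from \eqref{seqs} and \eqref{homP}. The middle term is the fiber product $Z=X\times_YP(y)$. It fits into an exact sequence
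\[
0\to A\to Z\to\pi^{-1}(B)\to0.
\]
Since $\cA$ is hereditary, the map $\Ext^1(C,X)\to\Ext^1(C,B)$ is onto. So there is a module $W\supset X$ and a surjection $W\to Y$ that extends $h$ and has kernel $A$. The length of $W$ is at most $mn$, hence $W\in\cA_m$, and $\pi$ lifts to a map $P(y)\to W$. The lift sends $\pi^{-1}(B)$ into $X$, and therefore splits the above sequence. We conclude by \eqref{schanuel}.

2) This is dual to 1).

3) Every extension of $X$ by $Y$ lies in $\cA_m$. The first claim follows because the syzygy functor is an equivalence. In the exact sequence
\[
0\to\Hom(\widetilde X,\widetilde Y)\to\Hom(\widetilde X,P(y))\to\Hom(\widetilde X,Y)\to\Ext^1_m(\widetilde X,\widetilde Y)\to0,
\]
the last three terms have dimensions $m|x||y|-s(x,y)$, $s(x,y)$ and $\hom(X,Y)-\langle x,y\rangle$.
\end{proof}

\subsection{The map $\kappa_m$}\label{sec.kappa}
The category $\cA_m$ is closed under submodules, quotients and degenerations. Hence the elements $M_Z$ with $Z\notin\cA_m$ span an ideal of $H$, and this ideal is also spanned by the $L_Z$ with $Z\notin\cA_m$. Let $H_m$ be the quotient. Its product is given by the same formula as that of $H$, with $\Ext^1_m$ in place of $\Ext^1$. We define
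\[
\cH_m=\bigoplus_{\lambda\in Q^+}H_m\,t_\lambda,\qquad t_\lambda t_{\lambda'}=t_{\lambda+\lambda'},\qquad t_\lambda[Z]=q^{\{z,\lambda\}}[Z]\,t_\lambda.
\]
The anti-automorphism $*$ extends to $\cH_m$ by $t_\lambda^*=t_\lambda$. By Theorem \ref{thm.L}, the elements $L_Z\diamond t_\lambda$ form a self-adjoint basis of $\cH_m$, with structural coefficients in $\Pos$.

In degrees less than $mn$, we set
\[
\kappa_m(M_X^+)=M_X,\quad \kappa_m(M_Y^-)=M_{\widetilde Y}\,t_y,\quad \kappa_m(K_\mu)=M_{I(\mu)}t_\mu,\quad \kappa_m(\tK_\mu)=M_{P(\mu)}t_\mu.
\]
We extend $\kappa_m$ linearly to $\D_{\geq0}$ in these degrees, sending $\xi^+\eta^-K_\mu\tK_\nu$ to the product of the images of its four factors. By 3) of Lemma \ref{lem.ext},
\[
\kappa_m([Y]^-)=q^{\gamma(y,y)-m|y|^2}\,[\widetilde Y]\,t_y.
\]
By \eqref{homP}, for $W\in\cA_m$ we have
\begin{equation}\label{timesK}
\begin{aligned}
{[W]}\,t_\lambda\cdot\kappa_m(K_\mu)&=q^{-2w\cdot\mu-m|\mu|^2}\,[W\oplus I(\mu)]\,t_{\lambda+\mu},\\
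[W]\,t_\lambda\cdot\kappa_m(\tK_\mu)&=q^{-2s(w,\mu)-m|\mu|^2}\,[W\oplus P(\mu)]\,t_{\lambda+\mu}.
\end{aligned}
\end{equation}

\begin{proposition}\label{prop.kappa}
The map $\kappa_m$ preserves products of degree less than $mn$. It descends to an injective map on $\tU_{<mn}$. For $\tau=(X,Y,\mu,\nu)$ of degree less than $mn$, we have
\begin{equation}\label{std}
\kappa_m(\bM_\tau)=M_{Z(\tau)}\diamond t_{y+\mu+\nu},\qquad Z(\tau)=X\oplus\widetilde Y\oplus I(\mu)\oplus P(\nu).
\end{equation}
\end{proposition}

\begin{proof}
\emph{The Cartan part.} By \eqref{split} and \eqref{homP}, the map $\kappa_m$ is multiplicative on the monomials $K_\mu\tK_\nu$. Moving $\kappa_m(K_\mu)$ from the left to the right of $[W]t_\lambda$ produces the exponent
\[
2w\cdot\mu-2s(\mu,w)+\{w,\mu\}=(\mu,w).
\]
For $\kappa_m(\tK_\mu)$ the exponent is $2s(w,\mu)-2w\cdot\mu+\{w,\mu\}=-(\mu,w)$. The dimension of $\widetilde Y$ is $-y$ modulo $\delta$, so these are the commutation relations of $\D$.

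\smallskip
\emph{The two halves.} Multiplicativity on $H^+$ is clear. On $H^-$, it follows from 3) of Lemma \ref{lem.ext}, the relation $t_x[\widetilde Y]=q^{\{x,y\}}[\widetilde Y]t_x$, and the identity
\[
\gamma(x,x)+\gamma(y,y)+\{x,y\}+2\gamma(x,y)=\gamma(x+y,x+y).
\]

\smallskip
\emph{The cross relation.} Set
\[
e(x,y)=\gamma(y-x,y)-m|y|^2,\qquad \mathsf n(X,Y)=q^{e(x,y)}\,[X\oplus\widetilde Y]\,t_y.
\]
Parts 1) and 2) of Lemma \ref{lem.ext} give
\begin{align*}
[X]\,\kappa_m([Y]^-)&=q^{e(x,y)}\sum_{h:X\to Y}[A\oplus\widetilde C\oplus P(b)]\,t_y,\\
\kappa_m([Y]^-)\,[X]&=q^{e(x,y)}\sum_{h:Y\to X}[C\oplus\widetilde A\oplus I(b)]\,t_y.
\end{align*}
In the first sum, $c-a=y-x$ and $b+c=y$. In the second, $a-c=y-x$ and $a+b=y$. Using \eqref{timesK} and
\[
\langle y-x,b\rangle+2s(y-x,b)=\gamma(y-x,b)=\langle x-y,b\rangle+2(y-x)\cdot b,
\]
we rewrite the two formulas as
\begin{align*}
[X]\,\kappa_m([Y]^-)&=\sum_{h:X\to Y}q^{\langle y-x,b\rangle}\,\mathsf n(A,C)\,\kappa_m(\tK_b),\\
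\kappa_m([Y]^-)\,[X]&=\sum_{h:Y\to X}q^{\langle x-y,b\rangle}\,\mathsf n(C,A)\,\kappa_m(K_b).
\end{align*}
Compare the first formula with \eqref{I}. By induction on $|x|$, we get $\kappa_m\N([X],[Y])=\mathsf n(X,Y)$. The second formula and \eqref{II} then give $\kappa_m([Y]^-[X]^+)=\kappa_m([Y]^-)[X]$. This proves multiplicativity. Since $I(\delta)=P(\delta)$, the map descends to $\tU_{<mn}$.

\smallskip
\emph{The standard basis.} We have just seen that $\kappa_m\N(M_X,M_Y)$ is the split term of $M_XM_{\widetilde Y}t_y$. By \eqref{split} and Lemma \ref{lem.ext}, it equals
\[
q^{\frac12\{x,y\}}M_{X\oplus\widetilde Y}\,t_y=M_{X\oplus\widetilde Y}\diamond t_y.
\]
For projective $P$, \eqref{split} gives $M_W\diamond M_P=M_{W\oplus P}$ in $H_m$. Formula \eqref{std} follows.

\smallskip
\emph{Injectivity.} We recover $\tau$ from $Z=Z(\tau)$ and $\lambda=y+\mu+\nu$. The dimension of $Z$ is $x-y+m|\lambda|\delta$, so it determines $w=x+\mu+\nu$. We have $|w|+|\lambda|<mn$. The indecomposable summands of $X$ have length at most $|w|$. All the other summands of $Z$ have length at least $mn-|\lambda|>|w|$. This determines $X$. The remaining nonprojective summands form the syzygy of $Y$, and determine $Y$. We then know $I(\mu)\oplus P(\nu)$, that is, the numbers $\mu_{i-1}+\nu_i$. Together with $\mu+\nu=\lambda-y$, they determine $(\mu,\nu)$ up to a multiple of $(\delta,-\delta)$.
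\end{proof}

\subsection{The coproduct}
For $u\in\D$ with $\Delta u=\sum u_1\otimes u_2$, set
\[
\tilde r(u)=\sum u_1K_{-\wt u_2}\otimes u_2.
\]
This map is multiplicative for the product \eqref{twist}. It agrees with $r$ on $H^+$ and with $\Delta$ on the Cartan part, and
\[
\tilde r(\eta^-)=\sum\eta_2^-K_{y_1}\otimes\eta_1^-\tK_{y_2}.
\]
Hence $\tilde r$ induces a map $\tU\to\tU\otimes\tU$. If $u$ has degree $d$, both tensor factors of $\tilde r(u)$ have degree at most $2d$.

An extension of two objects of $\cA_m$ lies in $\cA_{2m}$. So $r$ induces a map $H_{2m}\to H_m\otimes H_m$. Setting $r(t_\lambda)=t_\lambda\otimes t_\lambda$, we obtain a map $r:\cH_{2m}\to\cH_m\otimes\cH_m$ that is multiplicative for \eqref{twist}.

\begin{proposition}\label{prop.coproduct}
If $u\in\tU$ has degree $d$ and $2d<mn$, then
\[
r\,\kappa_{2m}(u)=(\kappa_m\otimes\kappa_m)\,\tilde r(u).
\]
\end{proposition}

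\begin{proof}
It suffices to check the formula on generators. It is clear on $H^+$. The terms of $r[W]$ that survive in $H_m\otimes H_m$ come from the submodules $V$ with
\[
\zeta^mW\subset V\subset\ker(\zeta^m|_W).
\]
If $W$ is projective in $\cA_{2m}$, there is exactly one such $V$. This gives the formula for $K_\mu$ and $\tK_\mu$.

For $u=[Y]^-$, we take $W=R'/\zeta^{2m}R$. Then $V=\zeta^mR''/\zeta^{2m}R$ with $R'\subset R''\subset R$. So $V$ corresponds to a submodule $Y_2=R''/R'$ of $Y$. Let $Y_1=Y/Y_2$. By \eqref{schanuel}, in $\cA_m$ we have
\[
V\cong\pi^{-1}(Y_2)\cong\widetilde Y_1\oplus P(y_2),\qquad W/V\cong I(y)/Y_2\cong\widetilde Y_2\oplus I(y_1).
\]
Both sides of the formula are thus sums over $Y_2\subset Y$ of multiples of $[W/V]t_y\otimes[V]t_y$. On the left, the exponent of $q$ is $\gamma(y,y)-2m|y|^2+\langle y_2,y_1\rangle$. On the right, by \eqref{timesK}, it is
\[
\langle y_1,y_2\rangle+\big(\gamma(y_2,y_2)+2y_1\cdot y_2-m|y|^2\big)+\big(\gamma(y_1,y_1)+2s(y_1,y_2)-m|y|^2\big).
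\]
Both exponents equal $\gamma(y_1,y_1)+\gamma(y_2,y_2)+3y_1\cdot y_2+s(y_1,y_2)-2m|y|^2$.
\end{proof}

Propositions \ref{prop.kappa} and \ref{prop.coproduct} together prove Theorem \ref{main1}.

\section{Canonical Basis of the Quantum Loop Algebra}\label{sec.basis}

\subsection{Construction of the basis}
The algebra $\tU$ is generated by $K_i$, $\tK_i$ and the elements $M_Z^\pm$ with $Z$ indecomposable. The images of these generators under $\kappa_m$ are self-adjoint, by \eqref{indec}. For $M_Z^-$, note that $\widetilde Z$ is the sum of an indecomposable module and a projective one. So $M_{\widetilde Z}$ is a $\diamond$-product of self-adjoint elements, and it commutes with $t_z$.

Since $\kappa_m$ is injective in any given degree for large $m$, there is a unique anti-automorphism $*$ of $\tU$ that fixes these generators and sends $q^{\frac12}$ to $q^{-\frac12}$. It commutes with every $\kappa_m$ and descends to $\U$.

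\begin{theorem}\label{thm.basis}
For every $\tau\in\mathcal T$ there is a unique self-adjoint element
\[
\bL_\tau\in\bM_\tau+\sum_{\tau'}q^{-1}\Z[q^{-1}]\,\bM_{\tau'}.
\]
These elements form a basis of $\tU$. If $\tau=(X,Y,\mu,\nu)$ has degree less than $mn$, then
\begin{equation}\label{kappaL}
\kappa_m(\bL_\tau)=L_{Z(\tau)}\diamond t_{y+\mu+\nu}.
\end{equation}
\end{theorem}

\begin{proof}
Uniqueness follows by applying $\kappa_m$ with $m$ large. Fix a bidegree $(w,\lambda)$ with $|w|+|\lambda|<mn$. Let $\Sigma$ be the finite set of modules $Z(\tau)$ with $\tau$ of this bidegree. The corresponding component of $\tU$ is stable under $*$. By \eqref{std}, the span of $\{M_Z\}_{Z\in\Sigma}$ in $H_m$ is also stable under $*$.

By Theorem \ref{thm.L}, the matrix of $*$ on this span is unitriangular with entries in $\Z[q^{\pm1}]$. For $Z\in\Sigma$, Lusztig's lemma \cite[24.2.1]{Lus} therefore provides a self-adjoint element of
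\[
M_Z+\sum_{Z'\in\Sigma,~Z'>Z}q^{-1}\Z[q^{-1}]M_{Z'}.
\]
By uniqueness in $H_m$, this element is $L_Z$. So $L_Z\diamond t_\lambda$ lies in the image of $\kappa_m$, and its preimage has the required properties.
\end{proof}

The central elements $K_i\tK_i$ and $K_\delta$ are self-adjoint, and multiplication by them sends standard basis elements to standard basis elements. By uniqueness, it acts in the same way on the $\bL_\tau$. Hence the images of $\bM_\tau$ and $\bL_\tau$ in $\U$ depend only on the triple
\[
(X,~\mu-\nu,~Y)\in\mathcal M\times Q_0\times\mathcal M,
\]
and they form two bases of $\U$ indexed by these triples.

\begin{definition}
The basis $\bB$ of $\U$ is the set of images of the elements $\bL_\tau$.
\end{definition}

\begin{example}
The Casimir element $C_i=\N(M_{S_i},M_{S_i})-q^{-1}K_i-q^{-1}\tK_i$ belongs to the basis, and $E_iF_i=C_i+q^{-1}K_i+q\tK_i$.

Now let $n=2$, and let $Z_0,Z_1$ be the indecomposables of length $2$. The element
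\[
c=L_{S_0\oplus S_1}=q^{-2}\big([S_0\oplus S_1]-[Z_0]-[Z_1]\big)
\]
is primitive, and $(c,c)=1-q^{-4}$. In $\D$ we get $[c^-,c^+]=(1-q^{-4})(K_\delta-\tK_\delta)$. This relation is compatible with $*$ only when $K_\delta=\tK_\delta$. So the restriction to level zero cannot be dropped.
\end{example}

\subsection{A bilinear form}
Let $\D^0$ be the Cartan part of $\D$. Let $\operatorname{tr}:\D\to\D^0$ be the right $\D^0$-linear map that fixes $1$ and kills $\N(\xi,\eta)$ whenever $x$ or $y$ is nonzero. By \eqref{N2} and \eqref{N4},
\begin{equation}\label{trace}
\operatorname{tr}\big(\N(\xi,\eta)\,\N(\xi',\eta')\big)=(\xi,\eta')\,(\xi',\eta)\,q^{-(x,y)}\,K_y\tK_x.
\end{equation}
For $\beta\in Q$, let $\sigma_\beta$ be the automorphism of $\D^0$ that multiplies $K_\mu\tK_\nu$ by $q^{(\nu-\mu,\beta)}$.

\begin{lemma}\label{lem.trace}
The map $\operatorname{tr}$ is the unique right $\D^0$-linear map $\D\to\D^0$ that fixes $1$, kills all elements of nonzero weight, and satisfies
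\begin{equation}\label{twtrace}
\operatorname{tr}(uv)=q^{(\beta,\beta)}\,\sigma_\beta\big(\operatorname{tr}(vu)\big)\,K_{-\beta}\tK_\beta\qquad\text{whenever }\wt u=-\wt v=\beta.
\end{equation}
\end{lemma}

\begin{proof}
For $u=\N(\xi,\eta)$ and $v=\N(\xi',\eta')$, the identity \eqref{twtrace} follows from \eqref{trace}. It is preserved when $u$ or $v$ is multiplied on the right by a Cartan monomial. So it holds in general.

Let $\epsilon$ be the difference of two such maps. It vanishes on $\D^0$. Let $\xi,\eta\in H_x$ with $x\neq0$, and set $f=\epsilon\N(\xi,\eta)$. By \eqref{N1} and induction on $|x|$, we have $\epsilon(\xi^+\eta^-)=\epsilon(\eta^-\xi^+)=f$. Hence $f=q^{(x,x)}\sigma_x(f)K_{-x}\tK_x$. The finite support of $f$ is then invariant under a nonzero translation, so $f=0$.
\end{proof}

For $u$ of bidegree $(w,\lambda)$, set
\[
\rho(u)=\omega(u)\diamond K_{-\lambda}\tK_{-w}.
\]
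Moving $K_{-\lambda}\tK_{-w}$ past $\omega(v)$ produces the exponent $-(\wt u,\wt v)$, which is symmetric in $u$ and $v$. Hence $\rho$ is an algebra automorphism of $\D$. It inverts all Cartan monomials. Both $\operatorname{tr}$ and $\rho$ descend to $\U$. For $u,v\in\U$, we define
\[
(u\,|\,v)=\text{the coefficient of $1$ in }\operatorname{tr}\big(u\,\rho(v)\big)\in\KK[Q_0].
\]

\begin{lemma}\label{lem.signed}
For $\mathbf b,\mathbf b'\in\bB$ we have $(\mathbf b\,|\,\mathbf b')\in\delta_{\mathbf b\mathbf b'}+q^{-1}\Z[q^{-1}]$. If $u$ is a self-adjoint element of the $\LL$-span of $\bB$ and $(u\,|\,u)\in1+q^{-1}\Z[q^{-1}]$, then $u\in\pm\bB$.
\end{lemma}

\begin{proof}
Formula \eqref{trace} gives
\[
\operatorname{tr}\big(\N(\xi,\eta)\,\rho\N(\xi',\eta')\big)=q^{-\langle x,x\rangle-\langle y,y\rangle}\,(\xi,\xi')\,(\eta,\eta').
\]
If we $\diamond$-multiply the two arguments by Cartan monomials $k$ and $k'$, the result is multiplied by $kk'^{-1}$ and by a power of $q^{\frac12}$. That power is trivial when $k=k'$. Hence the standard basis of $\U$ is orthogonal, and
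\[
(\bM_\tau\,|\,\bM_\tau)=\frac{|\Aut X|}{q^{2\hom(X,X)}}\cdot\frac{|\Aut Y|}{q^{2\hom(Y,Y)}}\in1+q^{-1}\Z[q^{-1}].
\]
This proves the first claim. Now write $u=\sum c_{\mathbf b}\mathbf b$, where each $c_{\mathbf b}\in\LL$ is invariant under $q^{\frac12}\mapsto q^{-\frac12}$. The top term of $(u\,|\,u)$ is the sum of the squares of the terms of maximal degree among the $c_{\mathbf b}$. So all $c_{\mathbf b}$ are integers, and $\sum c_{\mathbf b}^2=1$.
\end{proof}

\subsection{Braid group action}
In this subsection $n\geq3$. Let $\f\subset H$ be the subalgebra generated by the simple modules. Its double $\D(\f)$ is the Drinfeld double of type $\widehat{\mathfrak{sl}}_n$. In the normalization of \cite[\S1]{BG}, Lusztig's automorphism $T_i$ of $\D(\f)$ is given by
\[
K_\mu\mapsto K_{s_i\mu},\qquad \tK_\mu\mapsto\tK_{s_i\mu},\qquad E_i\mapsto F_i\diamond K_i^{-1},\qquad F_i\mapsto E_i\diamond\tK_i^{-1},
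\]
\[
E_j\mapsto\frac{q^{\frac12}E_jE_i-q^{-\frac12}E_iE_j}{q-q^{-1}},\qquad F_j\mapsto\frac{q^{\frac12}F_jF_i-q^{-\frac12}F_iF_j}{q-q^{-1}}\qquad(j=i\pm1).
\]
It fixes the other $E_j$ and $F_j$.

By \cite{Sc,Hu}, we have $H=\f\otimes\KK[c_1,c_2,\dots]$, where $c_k$ is central and primitive of weight $k\delta$. By \eqref{cross}, the elements $c_k^\pm$ commute with $\D(\f)$, and $[c_k^+,c_l^-]$ is a multiple of $K_{k\delta}-\tK_{k\delta}$. So $T_i$ extends to an automorphism of $\D$ fixing every $c_k^\pm$. The braid relations still hold, and the action descends to $\U$. The map $T_i$ sends bidegree $(w,\lambda)$ to $(s_iw,s_i\lambda)$.

\begin{lemma}\label{lem.isometry}
The automorphism $T_i$ preserves the form $(~|~)$.
\end{lemma}

\begin{proof}
The map $T_i^{-1}\circ\operatorname{tr}\circ T_i$ satisfies the conditions of Lemma \ref{lem.trace}, so it equals $\operatorname{tr}$. It remains to check $\rho T_i=T_i\rho$ on generators. Both sides fix $E_i$ and $F_i$. For $E_j$ and $F_j$ with $j\neq i$, the equality follows from $\omega T_i(E_j)=T_i(F_j)$. It is clear on the Cartan part and on the $c_k^\pm$.
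\end{proof}

Let $\bD\subset\D$ be the $\LL$-span of the elements $\N([X],[Y])K_\mu\tK_\nu$, $\mu,\nu\in Q$. By \eqref{I} and \eqref{II}, it is the $\LL$-algebra generated by $\mathbf H^+$, $\mathbf H^-$ and the Cartan monomials. Its image in $\U$ is the $\LL$-span of $\bB$.

\begin{lemma}\label{lem.lattice}
We have $T_i(\bD)\subset\bD$. Moreover, $\U$ is generated by the $E_j$, $F_j$, $K_j^{\pm1}$ together with elements of $\bB$ that are fixed by $T_i$.
\end{lemma}

\begin{proof}
Nonzero scalars act freely on nonsplit extensions and on nonzero morphisms. So in \eqref{split}, \eqref{I} and \eqref{II}, all terms other than the split one are divisible by $q^2-1$. By checking on generators, we obtain
\begin{equation}\label{divide}
\frac{uv-q^p\,vu}{q^2-1}\in\bD\qquad\text{if}\quad p\equiv(w,w')+(\lambda,\lambda')\pmod 2,
\end{equation}
for $u,v\in\bD$ of bidegrees $(w,\lambda)$ and $(w',\lambda')$. We call such an element a \emph{divided commutator}. The congruence in \eqref{divide} is invariant under $T_i$. Hence the $\LL$-algebra
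\[
\mathbf H'=\{\xi\in\mathbf H\mid T_i(\xi^+)\in\bD\}
\]
is closed under divided commutators. It contains the simple modules, by \eqref{divide} and the formulas for $T_i$.

Let $V_k$ be the indecomposable of length $kn$ with top $S_{i+2}$. Since $n\geq3$, there are no morphisms or extensions between $V_k$ and $S_i$, in either direction. So $[V_k]^+$ commutes with $E_i$, $F_i$ and $K_i$. Write $[V_k]$ as a polynomial in the $c_l$ with coefficients in $\f$. Each coefficient again commutes with $E_i$, $F_i$ and $K_i$. Such an element is fixed by $T_i$, for the following reason. On integrable modules, $T_i$ is conjugation by an operator built from $E_i,F_i,K_i$, and these modules separate the elements of $\U_q(\widehat{\mathfrak{sl}}_n)$ \cite[37.1.2, 3.5.4]{Lus}. Moreover, each bihomogeneous component of $\D(\f)$ embeds into $\U_q(\widehat{\mathfrak{sl}}_n)$. Thus $T_i$ fixes $[V_k]^+$. Since $T_i$ commutes with $\rho$, it also fixes $[V_k]^-$.

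We claim that every indecomposable $[Z]$ is obtained from the $[S_j]$ and the $[V_k]$ by divided commutators and $\LL$-linear combinations. We use induction on the length $\ell\geq2$ of $Z$. Let $S_j$ be its top and $Z'$ its radical.
\begin{itemize}
\item If $n\nmid\ell$, then $\Ext^1(Z',S_j)=0$. Up to a power of $q$, the element $[Z]$ is a divided commutator of $[S_j]$ and $[Z']$.
\item If $\ell=kn$, then $[S_j][Z']-[Z'][S_j]=(q-q^{-1})([Z]-[Z''])$, where $Z''$ is the indecomposable of length $\ell$ with top $S_{j+1}$. Letting $j$ vary, we obtain all indecomposables of length $kn$ from $V_k$.
\end{itemize}
This proves the claim, so $\mathbf H'=\mathbf H$. Since $\rho$ preserves $\bD$ and commutes with $T_i$, we also get $T_i(\mathbf H^-)\subset\bD$. The claim also gives the second statement, because the elements $M_{V_k}^\pm$ are standard and self-adjoint, and hence lie in $\bB$.
\end{proof}

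\smallskip
\paragraph{{\bf Proof of Theorem \ref{main2}.}}
Part c) and the parametrization in d) hold by construction. On $H^\pm$, the anti-automorphism $*$ agrees with that of Theorem \ref{thm.L}, since both fix the indecomposables. By uniqueness in Theorem \ref{thm.basis}, the elements $L_X^\pm$ lie in $\bB$. This completes d).

To compute a product $\bL_\tau\bL_{\tau'}$, choose $m$ large and apply $\kappa_m$. By \eqref{kappaL}, its coefficients are structural coefficients of $\cH_m$, so they lie in $\Pos$. In the same way, Proposition \ref{prop.coproduct} and Theorem \ref{thm.L} show that the coefficients of $\tilde r(\bL_\tau)$ lie in $\Pos$. The coproduct $\Delta$ is obtained from $\tilde r$ by multiplying the first factor by Cartan monomials. These permute $\bB$ up to powers of $q^{\frac12}$. Part a) follows.

The rotation and $\omega$ commute with $*$ and permute the standard basis. So they permute $\bB$.

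Finally, let $n\geq3$. The map $T_i$ sends each generator listed in Lemma \ref{lem.lattice} to an element of $\bB$. For $E_{i\pm1}$ and $F_{i\pm1}$, this follows from Example \ref{ex.A2}. In particular, $T_i$ commutes with $*$ on $\U$. By Lemmas \ref{lem.signed}, \ref{lem.isometry} and \ref{lem.lattice}, it permutes $\bB$ up to signs. Let $\bB'=\{\mathbf b\in\bB\mid T_i\mathbf b\in\bB\}$. For $\mathbf b,\mathbf b'\in\bB'$, both $\mathbf b\mathbf b'$ and $T_i(\mathbf b\mathbf b')$ have positive coefficients, by a). So every element of $\bB$ occurring in $\mathbf b\mathbf b'$ lies in $\bB'$. The span of $\bB'$ is thus a subalgebra containing a set of generators. Hence $\bB'=\bB$, which proves b). \qed

\section{Kac--Moody Quantum Groups}\label{sec.KM}

Let $\g$ be a symmetrizable Kac--Moody algebra, with $(\alpha_i,\alpha_i)=2d_i$. We now take for $H$ Lusztig's algebra $\f$, with generators $\theta_i$ and $(\theta_i,\theta_i)=(1-q^{-2d_i})^{-1}$. Then
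\[
\U_q(\g)=\D(\f)\big/(K_\mu\tK_\mu-1).
\]

\subsection{A positive basis}
By \cite{KL}, the indecomposable projective modules over the quiver Hecke algebras give a homogeneous basis $\mathcal P$ of $\f$ in which the product and $r$ have coefficients in $\mathbb N[q^{\pm1}]$. For symmetric $\g$, one may take the canonical basis \cite[14.4.13]{Lus}. The dual basis $\mathcal P^\vee$ has the same property, since duality exchanges the product and $r$.

\begin{proof}[Proof of Theorem \ref{main3} a)]
Consider the bases $\{\xi^+K_\mu\}_{\xi\in\mathcal P}$ of $B^+$ and $\{\eta^-\tK_\nu\}_{\eta\in\mathcal P^\vee}$ of $B^-$. Their products, their coproducts and the values of $\varphi$ on them all have coefficients in $\mathbb N[q^{\pm1}]$. By \eqref{N2} and \eqref{N3}, so do the product and the coproduct of the basis $\N(\xi^+K_\mu,\eta^-\tK_\nu)$ of $\D(\f)$. By \eqref{N4}, the elements $\N(\xi,\eta)K_\mu$ form the desired basis of $\U_q(\g)$.
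\end{proof}

\subsection{An obstruction}
Let $\{b\}$ be the canonical basis of $\f$, let $\{b^\vee\}$ be its dual, and let $\f^\vee$ be the $\LL$-span of the $b^\vee$. By \cite[14.2.3]{Lus}, both Gram matrices are congruent to the identity modulo $q^{-1}\Z[[q^{-1}]]$.

\begin{lemma}\label{lem.pole}
If $\g$ is not of finite type, the form is not $\LL$-valued on $\f^\vee$.
\end{lemma}

\begin{proof}
We may assume that $\g$ is indecomposable.

Suppose first that $\g$ is indefinite. Then there is $\nu\in Q^+$ with $p:=\frac12(\nu,\nu)+\sum d_i\nu_i<0$. Let $G(q)$ be the Gram matrix of the canonical basis of $\f_\nu$. By \cite[1.2.11, 14.4.3]{Lus}, we have $G(q^{-1})=\pm q^{-p}G(q)\sigma$ for a permutation matrix $\sigma$. Hence
\[
G(q^{-1})^{-1}=\pm q^{p}\sigma^{-1}G(q)^{-1}.
\]
If $G(q)^{-1}$ had Laurent polynomial entries, the left side would have entries in $\Z[q]$, and the right side in $q^{-1}\Z[q^{-1}]$. This is impossible.

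Now suppose that $\g$ is affine. Choose a vertex $0$ whose coefficient in the null root $\delta$ is $1$. Below, $j$ and $k$ range over the other vertices. Let $V$ be the orthogonal complement of $J=\sum_j\f\theta_j$. With Lusztig's derivations ${}_jr$, define operators on $V$ by
\[
f_j\xi=\theta_j\xi-q^{(\alpha_j,x)}\xi\theta_j,\qquad e_j\xi=(\theta_j,\theta_j)\,q^{d_j-(\alpha_j,x)}\;{}_jr(\xi),\qquad\xi\in V_x.
\]
They are adjoint for the rescaled form $q^{-(x,x)/2}(~,~)$ on $V_x$. The Leibniz rule gives
\[
(e_jf_k-f_ke_j)\,\xi=\delta_{jk}\,\frac{q^{-(\alpha_j,x)}-q^{(\alpha_j,x)}}{q^{d_j}-q^{-d_j}}\,\xi.
\]
We have $e_j\theta_0=0$, and the rescaled norm of $\theta_0$ is $(q^{d_0}-q^{-d_0})^{-1}$. Therefore the rescaled pairings of the vectors $f_{j_1}\cdots f_{j_l}\theta_0$ change sign under $q\mapsto q^{-1}$. In weight $\delta$ the rescaling is trivial.

The orthogonal projection $\f_\delta\to V_\delta$ sends a monomial $\theta_{j_1}\cdots\theta_{j_l}\theta_0$ to $f_{j_1}\cdots f_{j_l}\theta_0$, and kills the other monomials. Each $b$ is a combination of monomials with coefficients invariant under $q\mapsto q^{-1}$. The ideal $J$ is spanned by a subset of the canonical basis \cite[14.3.2]{Lus}. Specializing to $q=1$ and using the PBW theorem, we see that the number of $b\notin J$ of weight $\delta$ is $\dim\g_\delta>0$. Their projections form a basis of $V_\delta$, and the corresponding $b^\vee$ form the dual basis. Hence, for such $b$, the norm $(b^\vee,b^\vee)$ changes sign under $q\mapsto q^{-1}$. It also lies in $1+q^{-1}\Z[[q^{-1}]]$, so it is not a Laurent polynomial.
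\end{proof}

\begin{proof}[Proof of Theorem \ref{main3} b)]
Suppose that such a basis exists, and let $\mathbf A$ be its $\LL$-span. It is an $\LL$-algebra. By Lemma \ref{lem.pole}, there are $\xi,\eta\in\f^\vee$ of the same weight $\nu$ with $(\xi,\eta)\notin\LL$. Choose them with $|\nu|$ minimal.

We have $r(\f^\vee)\subset\f^\vee\otimes\f^\vee$. By \eqref{N1}, \eqref{N4} and induction, $\N(\xi',\eta')\in\mathbf A$ for all $\xi',\eta'\in\f^\vee$ of a common weight $\nu'$ with $|\nu'|<|\nu|$. Subtracting the two formulas in \eqref{N1}, we get
\[
\eta^-\xi^+-\xi^+\eta^-\equiv(\xi,\eta)\,(K_\nu-K_{-\nu})\pmod{\mathbf A}.
\]
The left side lies in $\mathbf A$, and $K_\nu$, $K_{-\nu}$ are distinct basis elements. Therefore $(\xi,\eta)\in\LL$, a contradiction.
\end{proof}

\begin{thebibliography}{CLPRW}

\bibitem[BG]{BG} A. Berenstein and J. Greenstein, \emph{Double canonical bases}, Adv. Math. \textbf{316} (2017), arXiv:1411.1391.

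\bibitem[Bra]{Bra} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups \textbf{8} (2003).

\bibitem[Bri]{Bri} T. Bridgeland, \emph{Quantum groups via Hall algebras of complexes}, Ann. of Math. \textbf{177} (2013).

\bibitem[CLPRW]{CLPRW} J. Chen, M. Lu, X. Pan, S. Ruan and W. Wang, \emph{iQuantum groups and iHopf algebras I, II}, preprints.

\bibitem[DDF]{DDF} B. Deng, J. Du and Q. Fu, \emph{A double Hall algebra approach to affine quantum Schur--Weyl theory}, London Math. Soc. Lecture Note Ser. \textbf{401}, 2012.

\bibitem[DT]{DT} Y. Doi and M. Takeuchi, \emph{Multiplication alteration by two-cocycles}, Comm. Algebra \textbf{22} (1994).

\bibitem[FH]{FH} J. Fang and X. He, \emph{Thickening realization and positivity properties of canonical bases}, arXiv:2609.06676.

\bibitem[FS]{FS} Q. Fu and T. Shoji, \emph{Positivity properties for canonical bases of modified quantum affine $\mathfrak{sl}_n$}, Math. Res. Lett. \textbf{25} (2018).

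\bibitem[Go]{Go} M. Gorsky, \emph{Semi-derived and derived Hall algebras for stable categories}, Int. Math. Res. Not. (2018).

\bibitem[Gr]{Gr} J. A. Green, \emph{Hall algebras, hereditary algebras and quantum groups}, Invent. Math. \textbf{120} (1995).

\bibitem[Hu]{Hu} A. Hubery, \emph{Symmetric functions and the centre of the Ringel--Hall algebra of a cyclic quiver}, Math. Z. \textbf{251} (2005).

\bibitem[KL]{KL} M. Khovanov and A. Lauda, \emph{A diagrammatic approach to categorification of quantum groups II}, Trans. Amer. Math. Soc. \textbf{363} (2011).

\bibitem[LPa]{LPa} M. Lu and X. Pan, \emph{Dual and double canonical bases of quantum groups}, preprint.

\bibitem[LPe]{LPe} M. Lu and L. Peng, \emph{Semi-derived Ringel--Hall algebras and Drinfeld double}, Adv. Math. \textbf{383} (2021), arXiv:1608.03106.

\bibitem[Lu91]{Lu91} G. Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. \textbf{4} (1991).

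\bibitem[Lu93]{Lus} G. Lusztig, \emph{Introduction to quantum groups}, Progr. Math. \textbf{110}, Birkh\"auser, 1993.

\bibitem[Qin]{Qin} F. Qin, \emph{Quantum groups via cyclic quiver varieties I}, Compos. Math. \textbf{152} (2016).

\bibitem[Ri]{Ri} C. M. Ringel, \emph{The composition algebra of a cyclic quiver}, Proc. London Math. Soc. \textbf{66} (1993).

\bibitem[Sc]{Sc} O. Schiffmann, \emph{The Hall algebra of a cyclic quiver and canonical bases of Fock spaces}, Int. Math. Res. Not. (2000).

\bibitem[Sh]{Sh} L. Shen, \emph{Cluster nature of quantum groups}, arXiv preprint, 2022.

\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, \emph{On the decomposition matrices of the quantized Schur algebra}, Duke Math. J. \textbf{100} (1999).

\end{thebibliography}

\end{document}
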